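\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\bt}{b^{(2)}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cd}{cd}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem{itheo}{Theorem}
\newtheorem{pb}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{idefi}[itheo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rmq}[theo]{Remark}
\numberwithin{equation}{section}

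\title{On the dimension and the $\ell^2$-homology\\ of the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a closed orientable surface of genus $g\geq 2$. Its Torelli group carries the Johnson filtration $J_1\supseteq J_2\supseteq\cdots$, the analogue for surfaces of the Andreadakis filtration. Farb asked for the cohomological dimension of $J_k$. For $k\geq 3$, it was only known to lie between $g-1$ and $2g-3$. We prove that it is $2g-3$. We also compute all the $\ell^2$-Betti numbers of all the $J_k$, including the Torelli group itself: the one of degree $2g-3$ is infinite, and the others vanish.
\end{abstract}

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $S=S_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures and negative Euler characteristic. Let $\Mod(S)$ be the group of orientation-preserving mapping classes fixing each puncture. It acts by outer automorphisms on $\pi=\pi_1(S)$, and on the quotients of $\pi$ by the terms of its lower central series $\pi=\Gamma_1\pi\supseteq\Gamma_2\pi\supseteq\cdots$. The kernels
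\[J_k(S):=\ker\big(\Mod(S)\longrightarrow\Out(\pi/\Gamma_{k+1}\pi)\big)\]
form the \emph{Johnson filtration}. Its first term is the \emph{Torelli group} $\I(S)$. For the closed surface $S_g$, the second term is the \emph{Johnson kernel}, which is generated by the twists along separating curves \cite{Johnson2}.

Bestvina, Bux and Margalit \cite{BBM} found the cohomological dimensions of these two groups: $\cd\I(S_g)=3g-5$ and $\cd J_2(S_g)=2g-3$. The remaining cases of the following problem of Farb \cite[Problem 5.9]{Farb} are recorded as a question in \cite[\S 1]{BBM}.

\begin{pb}[Farb]\label{pb_Farb}
What is the cohomological dimension of $J_k(S_g)$?
\end{pb}

For $k=2$, the lower bound comes from $2g-3$ commuting Dehn twists. These twists do not belong to $J_3$. For $k\geq3$, Farb's abelian subgroups give only
\[g-1\leq\cd J_k(S_g)\leq 2g-3.\]

We approach Problem \ref{pb_Farb} through $\ell^2$-Betti numbers, denoted by $\bt_j$. Those of $\Mod(S)$ vanish except in degree $3g-3+n$ \cite[Appendix D]{Kida}. For the Torelli subgroup of $\Out(F_n)$, Gaboriau and No\^us \cite{GN} proved non-vanishing in the top degree. The group $\I(S_2)$ is free of infinite rank \cite{Mess}, but for $g\geq 3$ we know of no earlier answer to the next question, even for $k=1$.

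\begin{pb}\label{pb_l2}
What are the $\ell^2$-Betti numbers of $J_k(S_g)$?
\end{pb}

\begin{idefi}
A group $G$ is \emph{concentrated in degree $d$} if $\bt_j(G)=0$ for all $j\neq d$. No condition is put on $\bt_d(G)$.
\end{idefi}

The two theorems below answer both problems completely.

\begin{itheo}[Th.\ \ref{th_l2} and Prop.\ \ref{prop_thick}]\label{main_l2}
Suppose that $g\geq1$ and that $d:=2g-3+n\geq1$. Let $G$ be a subgroup of $\I(S_{g,n})$ containing some term of the Johnson filtration. Then
\[\bt_j(G)=\begin{cases}\infty&\text{if }j=d,\\ 0&\text{otherwise.}\end{cases}\]
If $n=0$ and $g\geq3$, it is enough that $G$ contain some term of the lower central series of $\I(S_g)$.
\end{itheo}

\begin{itheo}[Th.\ \ref{th_cd} and Th.\ \ref{th_top}]\label{main_cd}
For all $g\geq2$ and $k\geq2$,
\[\cd J_k(S_g)=2g-3.\]
Moreover, $H_{2g-3}(J_k(S_g);\Z)$ contains a free module of infinite rank over the group ring of $\I(S_g)/J_k(S_g)$.
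\end{itheo}

For $k=2$, the last statement is due to Gaifullin \cite{Gaifullin2}, who used tori of Dehn twists and the Casson invariant. In Theorem \ref{main_l2}, the vanishing above degree $d$ for closed surfaces also follows from \cite{BBM}, and the main work is the vanishing below degree $d$. By contrast, the ordinary homology of $\I(S_g)$ has infinite rank in every degree from $2g-3$ to $3g-5$ \cite{BBM,Gaifullin1}.

\medskip

Our starting point is Darn\'e's treatment of the Andreadakis problem for subgroups \cite{Darne}. He studies a filtration by restricting it to an iterated almost-direct product. There the lower central series splits (as found by Falk and Randell \cite{FR}), the series of one factor acts on that of the other, and one can argue one factor at a time. We use these two properties to shrink one factor of a term of the lower central series while leaving the other unchanged. A comparison of growth rates then kills the $\ell^2$-homology below the top degree (Theorem \ref{th_adp}). This reaches the Torelli group because the stabilizer of a multicurve with planar complement is, up to a central factor, a product of pure braid groups.

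Section \ref{sec_l2} recalls the algebraic description of $\ell^2$-Betti numbers, and Section \ref{sec_adp} deals with almost-direct products. In Section \ref{sec_cut}, we reduce to planar complements by means of the complex of cycles of \cite{BBM} and the trees of Kent, Leininger and Schleimer \cite{KLS}. Theorems \ref{main_l2} and \ref{main_cd} are proved in Sections \ref{sec_first} and \ref{sec_second}.

\tableofcontents

\section{\texorpdfstring{$\ell^2$}{l2}-Betti numbers and division rings}\label{sec_l2}

All groups are countable, and coefficients for group homology are right modules. In this section, groups are moreover assumed to be residually torsion-free nilpotent.

For such a group $G$, let $\D_G$ be the division closure of $\mathbb CG$ in the algebra of operators affiliated with its von Neumann algebra. Being locally indicable, $G$ satisfies the strong Atiyah conjecture \cite{JL}. This has the following standard consequences.

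\begin{fact}\textup{\cite[Ch.\ 8 and 10]{Luck}.}\label{fact_D}
\begin{enumerate}[label=(\roman*)]
\item $\D_G$ is a division ring, and $\bt_j(G)=\dim_{\D_G}H_j(G;\D_G)$.
\item For a subgroup $H$ of $G$, the division subring of $\D_G$ generated by $\mathbb CH$ is $\D_H$.
\item If $L$ is normal in $G$, the subring generated by $\D_L$ and $G$ is a crossed product $\D_L*(G/L)$. That is, $G$ normalizes $\D_L$, and any set of coset representatives is a basis of this subring over $\D_L$.
\end{enumerate}
\end{fact}

Since extension of scalars between division rings is exact, every subgroup $H$ of $G$ satisfies
\begin{equation}\label{eq_sub}
\dim_{\D_G}H_j(H;\D_G)=\bt_j(H).
\end{equation}

\subsection{Nilpotent quotients}

A Noetherian domain $R$ has an Ore division ring of fractions $D$, which is flat over $R$. The \emph{rank} of a left $R$-module $W$ is $\dim_D(D\otimes_RW)$. It is the supremum of the ranks of the free submodules of $W$.

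The following way of viewing $\ell^2$-homology is well known. For abelian quotients it plays a central role in \cite{Kielak}.

\begin{prop}\label{prop_rank}
Let $L$ be a normal subgroup of $E$ such that $E/L$ is finitely generated, torsion-free and nilpotent. For $L\subseteq G\subseteq E$, put $R_G:=\D_L*(G/L)$. Then $W:=H_j(L;\D_L)$ is a left $R_E$-module and, for every such $G$:
\begin{enumerate}[label=(\roman*)]
\item $R_G$ is a Noetherian domain;
\item $W\cong H_j(G;R_G)$ as an $R_G$-module;
\item $\bt_j(G)$ is the rank of $W$ over $R_G$.
\end{enumerate}
In particular, if $L$ is concentrated in degree $d$, then so is $G$.
\end{prop}

\begin{proof}
The group $G/L$ is poly-$\Z$, so $R_G$ is an iterated skew Laurent polynomial ring over $\D_L$. This gives (i).

Let $C_*$ be a free resolution of $\Z$ over $\Z E$. We have $R_G\cong\D_L\otimes_{\Z L}\Z G$, and likewise for $E$. So the natural maps
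\[\D_L\otimes_{\Z L}C_*\longrightarrow R_G\otimes_{\Z G}C_*\longrightarrow R_E\otimes_{\Z E}C_*\]
are isomorphisms. The second one is $R_G$-linear. This defines the module structure and gives (ii).

The ring of fractions of $R_G$ is a division subring of $\D_G$ containing $\mathbb CG$, so it is $\D_G$. By flatness, $H_j(G;\D_G)\cong\D_G\otimes_{R_G}W$, which is (iii).
\end{proof}

\subsection{Actions on contractible complexes}

\begin{prop}\label{prop_action}
Let $G$ act cellularly on a contractible CW-complex, the stabilizer $G_\sigma$ of each cell $\sigma$ fixing it pointwise. Suppose that each $G_\sigma$ is concentrated in degree $d-\dim\sigma$. Then $G$ is concentrated in degree $d$, and $\bt_d(G)\geq\bt_d(G_v)$ for every vertex $v$.
\end{prop}

\begin{proof}
We use the spectral sequence \cite[VII.7]{Brown}
\begin{equation}\label{eq_ss}
E^1_{p,q}=\bigoplus_{\sigma}H_q(G_\sigma;V)\ \Longrightarrow\ H_{p+q}(G;V),
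\end{equation}
where $\sigma$ runs over representatives of the orbits of $p$-cells. For $V=\D_G$, it is a spectral sequence of left $\D_G$-vector spaces. By \eqref{eq_sub}, its first page is supported on the line $p+q=d$, so it degenerates.
\end{proof}

\section{The lower central series of an almost-direct product}\label{sec_adp}

\subsection{General setting}

A semi-direct product $B\rtimes F$ is \emph{almost-direct} if $F$ acts trivially on $B^{ab}$.

\begin{prop}\textup{\cite{FR}, \cite[\S 3.1]{Darne}.}\label{prop_dec}
In an almost-direct product $B\rtimes F$, we have, for all $i,k\geq1$:
\[\Gamma_k(B\rtimes F)=\Gamma_kB\rtimes\Gamma_kF\qquad\text{and}\qquad[\Gamma_kF,\Gamma_iB]\subseteq\Gamma_{k+i}B.\]
\end{prop}

\begin{defi}
The trivial group is an \emph{iterated almost-direct product of length $0$}. For $d\geq1$, an \emph{iterated almost-direct product of length $d$} is an almost-direct product $B\rtimes F$, where $B$ has length $d-1$ and $F$ is a finitely generated \emph{non-abelian} free group.
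\end{defi}

Such a group $P$ has a finite classifying space of dimension $d$. By Proposition \ref{prop_dec} and induction, it is residually nilpotent and each $P/\Gamma_kP$ is torsion-free, since free groups have these properties. The class is stable under direct products, and lengths add, because $(B\rtimes F)\times P'=(B\times P')\rtimes F$.

\begin{ex}\label{ex_braids}
Let $P_n$ be the pure braid group ($n\geq2$), with its usual generators $A_{ij}$. Let $K_i$ be the kernel of the map $P_n\to P_i$ forgetting the last $n-i$ strands. Then $K_i=K_{i+1}\rtimes F_i$, where $F_i=\langle A_{1,i+1},\dots,A_{i,i+1}\rangle$ is free of rank $i$. The group $K_{i+1}$ is generated by the $F_j$ with $j>i$, and $F_i$ normalizes each of these and acts trivially on its abelianization. So the product is almost-direct.

Thus $\overline P_n:=K_2$ is an iterated almost-direct product of length $n-2$. The group $P_n$ is the direct product of $\overline P_n$ and its center, and $\overline P_n\cong\Mod(S_{0,n+1})$ \cite[\S 9.3]{FM}.
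\end{ex}

\subsection{The top degree}

In the top degree, counting dimensions is enough. Poly-free subgroups are used for a similar purpose in \cite{GN}.

\begin{lem}\label{lem_top}
Let $P$ be an iterated almost-direct product of length $d$. For every ring morphism from $\Z P$ to a division ring $D$, we have $H_d(P;D)\neq0$.
\end{lem}

\begin{proof}
This is clear if $d=0$. Otherwise, write $P=B\rtimes F$, with $F$ of rank $r\geq2$. The $D$-vector space $V=H_{d-1}(B;D)$ is finite-dimensional, and it is non-zero by induction. As $\cd B\leq d-1$ and $\cd F=1$, the Hochschild--Serre spectral sequence gives $H_d(P;D)\cong H_1(F;V)$. This is the kernel of a $D$-linear map $V^r\to V$, so it is non-zero.
\end{proof}

\begin{cor}\label{cor_top}
Let $P$ be as above, and let $N$ be a normal subgroup with $P/N$ torsion-free nilpotent. Then $H_d(N;\Z)$ contains a free $\Z[P/N]$-module of rank one.
\end{cor}

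\begin{proof}
Let $D$ be the ring of fractions of the Noetherian domain $\Z[P/N]$. By Shapiro's lemma and flatness, $D\otimes_{\Z[P/N]}H_d(N;\Z)\cong H_d(P;D)\neq0$.
\end{proof}

\subsection{The vanishing theorem}

\begin{theo}\label{th_adp}
Let $P$ be an iterated almost-direct product of length $d$, and let $G$ be a subgroup containing $\Gamma_kP$ for some $k$. Then $G$ is concentrated in degree $d$, and $\bt_d(G)\geq[P:G]$.
\end{theo}

\begin{proof}
We may assume that $k\geq2$. Put $N=\Gamma_kP$ and apply Proposition \ref{prop_rank} to $N\subseteq G\subseteq P$. By Lemma \ref{lem_top}, $\bt_d(P)\geq1$, so $H_d(N;\D_N)$ contains a copy of $\D_N*(P/N)$. This copy is free of rank $[P:G]$ over $\D_N*(G/N)$, whence the inequality.

By the same proposition, it remains to show that $N$ is concentrated in degree $d$. We argue by induction on $d$, the case $d=0$ being trivial. Write $P=B\rtimes F$, so that
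\[N=\Gamma_kB\rtimes\Gamma_kF.\]
The group $\Gamma_kB$ is concentrated in degree $d-1$, and $\Gamma_kF$ is free. By \eqref{eq_sub} and the Hochschild--Serre spectral sequence, $\bt_j(N)=0$ unless $j$ is $d-1$ or $d$. We prove that $\bt_{d-1}(N)=0$ in three steps.

\medskip\noindent
\emph{Step 1: shrinking the second factor.}
The group $Q:=B/\Gamma_kB$ is finitely generated and nilpotent, so it has polynomial growth \cite{Wolf}. Fix an integer $e\geq 0$ such that $|X^r|=O(r^e)$ for every finite subset $X$ of $Q$, and put $m=e+1$.

Since $F$ is non-abelian and $k\geq2$, the free group $\Gamma_kF$ has infinite rank. Choose an epimorphism $\alpha:\Gamma_kF\to\Z^m$, with kernel $K$, and consider the following subgroups of $P$:
\[E:=B\rtimes\Gamma_kF,\qquad C:=B\rtimes K,\qquad L:=\Gamma_kB\rtimes K.\]
By Proposition \ref{prop_dec}, $\Gamma_kF$ acts trivially on $Q$. Hence $bf\mapsto(\bar b,\alpha(f))$ is an epimorphism from $E$ to $Q\times\Z^m$, with kernel $L$. We thus have
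\begin{equation}\label{eq_product}
E/L=Q\times\Z^m,\qquad C/L=Q,\qquad N/L=\Z^m.
\end{equation}
We now use the notation of Proposition \ref{prop_rank} for $L\subseteq E$, with $W:=H_{d-1}(L;\D_L)$. We must show that $W$ has rank zero over $R_N=\D_L*\Z^m$.

\medskip\noindent
\emph{Step 2: $W$ is finitely generated over $R_C=\D_L*Q$.}
Since $C=LB$ and $L\cap B=\Gamma_kB$, the right $\Z B$-module $R_C$ is $\D_L\otimes_{\Z\Gamma_kB}\Z B$. By Shapiro's lemma, \eqref{eq_sub} and the induction hypothesis,
\[H_q(B;R_C)\cong H_q(\Gamma_kB;\D_L)=0\qquad\text{for }q<d-1.\]
The Hochschild--Serre spectral sequence of $C=B\rtimes K$ then shows that the left $R_C$-linear map
\[H_{d-1}(B;R_C)\longrightarrow H_{d-1}(C;R_C)\cong W\]
is onto. Its source is finitely generated, because $B$ has a finite classifying space and $R_C$ is Noetherian.

\medskip\noindent
\emph{Step 3: comparing growth rates.}
Let $w_1,\dots,w_s$ generate $W$ over $R_C$, and let $t_1,\dots,t_m\in N$ lift a basis of $\Z^m$. For $q\in Q$, with a lift $\tilde q\in C$, put $R^q:=\D_L\tilde q\subseteq R_E$. This line does not depend on the lift, and $R^qR^{q'}=R^{qq'}$. As the product in \eqref{eq_product} is direct, we also have $t_iR^q=R^qt_i$.

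Choose a finite symmetric generating set $X$ of $Q$, containing $1$, and large enough that
\[t_iw_j\in\sum_{l=1}^s\sum_{q\in X}R^qw_l\qquad\text{for all }i,j.\]
The $\D_L$-subspaces
\[W_r:=\sum_{j=1}^s\sum_{q\in X^r}R^qw_j\]
form an increasing sequence with union $W$, and $\dim W_r\leq s|X^r|=O(r^e)$. From $t_iR^qw_j=R^qt_iw_j$, we get $t_iW_r\subseteq W_{r+1}$.

Let $w\in W$, say $w\in W_{r_0}$. The $(r+1)^m$ elements
\[t_1^{a_1}\cdots t_m^{a_m}w\qquad(0\leq a_i\leq r)\]
all lie in $W_{r_0+mr}$, whose dimension is $O(r^e)$. Since $m>e$, they are linearly dependent over $\D_L$ when $r$ is large. But the monomials $t_1^{a_1}\cdots t_m^{a_m}$ are linearly independent in $R_N$. So $w$ is killed by a non-zero element of $R_N$, and $W$ has rank zero.
\end{proof}

\subsection{The pure braid group}

Let $\mathcal A_k$ be the group of automorphisms of $F_n$ acting trivially on $F_n/\Gamma_{k+1}F_n$, and embed $P_n$ in $\Aut(F_n)$ by the Artin action. Then $\mathcal A_k\cap P_n=\Gamma_kP_n$ \cite[\S 6.2]{Darne}. For $k\geq2$, this group equals $\Gamma_k\overline P_n$. Theorem \ref{th_adp} therefore gives a genus zero counterpart of our main results.

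\begin{cor}\label{cor_braids}
Let $n\geq3$ and $k\geq2$. Then $\mathcal A_k\cap P_n$ has cohomological dimension $n-2$. Its $\ell^2$-Betti number of degree $n-2$ is infinite, and the others vanish.
\end{cor}

\begin{rmq}
For $k=2$, the dimension was found by Bianchi \cite{Bianchi}. He showed that $H_j(\Gamma_2P_n;\Z)$ has infinite rank for \emph{every} $j$ between $1$ and $n-2$. So the vanishing theorem fails for ordinary Betti numbers.
\end{rmq}

\section{Stabilizers of multicurves}\label{sec_cut}

Surfaces are connected and oriented, with finitely many punctures and negative Euler characteristic. We put $d(S):=-\chi(S)-1$, which is $2g-3+n$ for $S_{g,n}$.

A \emph{multicurve} $M$ is a possibly empty set of distinct isotopy classes of essential, non-peripheral simple closed curves, with disjoint representatives. The components of $S-M$ are again surfaces in the above sense. We use the following terminology.
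\begin{itemize}
\item $p(M)$ is the number of components of $S-M$, minus one.
\item $M$ is \emph{planar} if all these components have genus zero. It is a \emph{cut system} if moreover $p(M)=0$.
\item $\Mod_M$ is the subgroup of $\Mod(S)$ fixing each curve of $M$ together with its orientation. For a group $G$ with a morphism to $\Mod(S)$, we write $G_M$ for the preimage of $\Mod_M$.
\end{itemize}
If $S_0,\dots,S_{p(M)}$ are the components of $S-M$, restriction gives a central extension \cite[\S 3.6]{FM}
\begin{equation}\label{eq_cut}
1\longrightarrow\Z^M\longrightarrow\Mod_M\overset{\rho}{\longrightarrow}P_M:=\prod_i\Mod(S_i)\longrightarrow1,
\end{equation}
where $\Z^M$ is generated by the twists along the curves of $M$.

\subsection{Decomposition in the planar case}

\begin{prop}\label{prop_planar}
Let $M$ be a planar multicurve on $S$.
\begin{enumerate}[label=(\roman*)]
\item $P_M$ is an iterated almost-direct product of length $d(S)-p(M)$.
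\item The extension \eqref{eq_cut} splits, so that $\Mod_M\cong\Z^M\times P_M$.
\item Let $H=H_1(S;\Z)$, and let $H'$ be the image of $H_1(S-M;\Z)$ in $H$. Then $\Mod_M$ acts trivially on $H'$ and on $H/H'$.
\end{enumerate}
\end{prop}

\begin{proof}
Each $S_i$ is a sphere with $n_i\geq3$ punctures. By Example \ref{ex_braids}, $\Mod(S_i)\cong\overline P_{n_i-1}$ has length $n_i-3=-\chi(S_i)-1$. Adding these lengths gives (i).

A compact core of $S_i$ is a disk with $n_i-1$ holes. Its mapping class group relative to the boundary is the framed pure braid group $\Z^{n_i-1}\times P_{n_i-1}$, whose subgroup $\overline P_{n_i-1}$ maps isomorphically onto $\Mod(S_i)$. The cores are disjoint, so extension by the identity gives a section of $\rho$. This proves (ii).

By planarity, $H'$ is spanned by the curves of $M$ and the loops around the punctures of $S$. All these classes are fixed by $\Mod_M$. Pure braid groups are generated by twists, so $\Mod_M$ is generated by twists $T_c$ with $[c]\in H'$. Such a twist changes any class by a multiple of $[c]$. This proves (iii).
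\end{proof}

By (iii), the formula $f\mapsto f_*-1$ defines a morphism
\begin{equation}\label{eq_lambda}
\lambda:\Mod_M\longrightarrow\Hom(H/H',H'),
\end{equation}
whose kernel is $\I(S)_M$. In particular, $\Gamma_2\Mod_M\subseteq\I(S)$.

\begin{lem}\label{lem_cutsystem}
Suppose that $S$ has genus $g\geq1$ and that $d(S)\geq1$. Let $M$ be a cut system. Then $\rho$ is injective on $\I(S)_M$, and $P_M/\rho(\I(S)_M)$ is a non-trivial free abelian group.
\end{lem}

\begin{proof}
A basis of $H'$ is given by the classes $a_1,\dots,a_g$ of the curves of $M$ and, if $S$ is punctured, the loops around all the punctures but one. The group $H/H'$ has a basis $b_1,\dots,b_g$ dual to the $a_i$ for the intersection form. The image under $\lambda$ of the twist along the $i$-th curve of $M$ sends $b_i$ to $\pm a_i$ and the other $b_j$ to $0$. So $\lambda$ maps $\Z^M$ isomorphically onto a direct summand of $\Hom(H/H',H')$.

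It follows that $\Z^M\cap\I(S)=1$, and that $P_M/\rho(\I(S)_M)$ embeds in the free abelian group $\Hom(H/H',H')/\lambda(\Z^M)$.

Since $d(S)\geq1$, the basis of $H'$ contains an element $a'\neq a_1$. Choose a simple closed curve $c$ in $S-M$ with $[c]=a_1\pm a'$. Then $\lambda(T_c)$ sends $b_1$ to $\pm(a_1\pm a')$, so it does not lie in $\lambda(\Z^M)$. The quotient is therefore non-trivial.
\end{proof}

\subsection{Lowering the genus}

We need two contractible complexes. The first is the \emph{complex of cycles}.

\begin{theo}\textup{\cite[Th.\ E and Lem.\ 2.1]{BBM}.}\label{th_BBM}
Let $S$ be closed, of genus at least $2$, and let $x\in H_1(S;\Z)$ be non-zero. The group $\I(S)$ acts on a contractible polyhedral complex $\mathcal B_x$, whose cells are equivariantly indexed by certain non-empty oriented multicurves made of non-separating curves. The cell of $M$ has dimension $p(M)$. The vertices are the oriented multicurves whose homology classes are linearly independent and have $x$ as a combination with positive coefficients.
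\end{theo}

An element of $\I(S)$ preserving a multicurve fixes each of its curves \cite[Th.\ 1.2]{Ivanov}. So the stabilizer of the cell of $M$ is $\I(S)_M$, and it fixes this cell pointwise.

The second complex is a fiber of the map of curve complexes which fills in a puncture.

\begin{theo}\textup{\cite[Lem.\ 2.1 and \S 7]{KLS}.}\label{th_KLS}
Let $M$ be a non-empty multicurve on $S$, and let $S^*=S-\{z\}$. The following graph $T_M$ is a tree.
\begin{itemize}
\item Its vertices are the multicurves of $S^*$ which map bijectively onto $M$ when $z$ is filled in.
\item Its edges are the multicurves of $S^*$ which map onto $M$ and have one more curve than $M$. Two of their curves bound an annulus containing $z$, and deleting one or the other gives the two ends of the edge.
\end{itemize}
\end{theo}

Let $\widehat S$ be the closed surface obtained from $S$ by filling in all the punctures. We denote by $\widehat\I(S)$ the kernel of the action of $\Mod(S)$ on $H_1(\widehat S;\Z)$. It contains $\I(S)$.

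\begin{prop}\label{prop_genus}
Let $S$ have positive genus, let $G$ be a residually torsion-free nilpotent group with a morphism to $\widehat\I(S)$, and let $d$ be an integer. Suppose that $G_M$ is concentrated in degree $d-p(M)$ for every multicurve $M$ containing a non-separating curve. Then $G$ is concentrated in degree $d$, and $\bt_d(G)\geq\bt_d(G_M)$ for every cut system $M$.
\end{prop}

\begin{proof}
We argue by induction on the number of punctures. There are two initial cases.

If $S=S_{1,1}$, then $\widehat\I(S)$ is trivial. So $G=G_M$ for every cut system $M$, and there is nothing to prove.

If $S$ is closed, of genus at least $2$, orient the curves of a given cut system, and let $x$ be the sum of their classes. The cut system is then a vertex of $\mathcal B_x$, and we apply Proposition \ref{prop_action} to the action of $G$ on $\mathcal B_x$.

Now assume the statement for $S$, and let $G\to\widehat\I(S^*)$ satisfy the hypothesis for $S^*=S-\{z\}$. Filling in $z$ gives a morphism $G\to\widehat\I(S)$. Let $M$ be a multicurve of $S$ containing a non-separating curve. Then $G_M$ acts on the tree $T_M$.

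We claim that the stabilizer in $G_M$ of a cell $M^*$ of $T_M$ is $G_{M^*}$. For a vertex, this is clear. For an edge, give the two curves bounding the annulus parallel orientations. An element of the stabilizer preserves this pair of oriented curves, and it preserves the annulus. The annulus lies to the left of one curve and to the right of the other, so the two curves cannot be exchanged. This proves the claim, and shows that there are no inversions.

Each cell $M^*$ contains a non-separating curve, and $p(M^*)=p(M)+\dim M^*$. By Proposition \ref{prop_action}, $G_M$ is concentrated in degree $d-p(M)$. The statement for $S$ now shows that $G$ is concentrated in degree $d$.

Finally, a cut system $M^*$ of $S^*$ maps onto a cut system $M$ of $S$, and it is a vertex of $T_M$. Hence $\bt_d(G)\geq\bt_d(G_M)\geq\bt_d(G_{M^*})$.
\end{proof}

\section{First application: \texorpdfstring{$\ell^2$}{l2}-homology of the Torelli group}\label{sec_first}

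The quotients $\I(S)/J_k(S)$ are torsion-free nilpotent, and the $J_k(S)$ intersect trivially \cite{Asada,BL}. So Section \ref{sec_l2} applies to all subgroups of $\I(S)$.

\subsection{The filtrations induced on a stabilizer}

\begin{defi}
A subgroup $G$ of $\I(S)$ is \emph{thick} if, for every planar multicurve $M$, it contains $\Gamma_l\Mod_M$ for some $l$.
\end{defi}

A subgroup of $\I(S)$ containing a thick subgroup is clearly thick.

\begin{prop}\label{prop_thick}
Every $J_k(S)$ is thick. If $S$ is closed, of genus at least $3$, then every $\Gamma_k\I(S)$ is thick.
\end{prop}

Say that an action on an abelian group is \emph{unipotent} if there is a finite invariant filtration with trivial action on the factors. This property passes to subquotients, extensions and tensor products.

\begin{lem}\label{lem_unipotent}
Let $U$ act on a group $G$ by automorphisms, and unipotently on $G^{ab}$. For every $k$, there is a chain $G=N_0\supseteq\dots\supseteq N_r=\Gamma_kG$ of $U$-invariant normal subgroups of $G$ such that $U$ acts trivially on each $N_i/N_{i+1}$.
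\end{lem}

\begin{proof}
Each $\Gamma_iG/\Gamma_{i+1}G$ is an equivariant quotient of $(G^{ab})^{\otimes i}$, so $U$ acts unipotently on it. Refine the lower central series accordingly. The new terms are normal, as they lie between consecutive terms of a central series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_thick}]
Let $M$ be planar, and put $U=\Mod_M$. By Proposition \ref{prop_planar}, $U$ acts unipotently on $H=\pi^{ab}$. Apply the lemma to the preimage $\widetilde U$ of $U$ in $\Aut(\pi)$. We find that $\widetilde U$ acts trivially on the factors of a finite chain of normal subgroups going from $\pi/\Gamma_{k+1}\pi$ to $1$. By Kaloujnine's theorem \cite{Kaloujnine}, its image in $\Aut(\pi/\Gamma_{k+1}\pi)$ is nilpotent. So $\Gamma_lU\subseteq J_k(S)$ for some $l$.

Now let $S$ be closed, of genus at least $3$. By Johnson's computation \cite{Johnson3}, $\I(S)^{ab}$ has a finite $\Mod(S)$-invariant filtration whose factors are subquotients of $\Lambda^3H$ and of the $\Lambda^i(H/2H)$ for $i\leq2$. So $U$ acts unipotently on $\I(S)^{ab}$. The lemma, applied to the conjugation action, gives a chain from $N_0=\I(S)$ to $N_r=\Gamma_k\I(S)$ with $[U,N_i]\subseteq N_{i+1}$. By \eqref{eq_lambda}, $\Gamma_2U\subseteq N_0$. Hence $\Gamma_{r+2}U\subseteq N_r$.
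\end{proof}

\subsection{The computation}

\begin{theo}\label{th_l2}
Suppose that $S$ has positive genus and that $d:=d(S)\geq1$. Then every thick subgroup $G$ of $\I(S)$ is concentrated in degree $d$, and $\bt_d(G)=\infty$.
\end{theo}

\begin{proof}
We first prove the following statement for every multicurve $M$:
\begin{equation}\label{eq_claim}
G_M\text{ is concentrated in degree }d-p(M).
\end{equation}
We use induction on the sum $h(M)$ of the genera of the components of $S-M$.

Suppose that $h(M)=0$. By thickness, $G_M$ contains $L=\Gamma_l\Mod_M$ for some $l\geq2$. By Proposition \ref{prop_planar}, $L\cong\Gamma_lP_M$, and $\Mod_M/L\cong\Z^M\times P_M/\Gamma_lP_M$ is finitely generated, torsion-free and nilpotent. The same is then true of its subgroup $G_M/L$. By Theorem \ref{th_adp}, $L$ is concentrated in degree $d-p(M)$. So is $G_M$, by Proposition \ref{prop_rank}.

Suppose that $h(M)>0$, and let $S'$ be a component of $S-M$ of positive genus. Restriction gives a morphism $G_M\to\Mod(S')$, and we check that it lands in $\widehat\I(S')$. Let $f\in G_M$ and $y\in H_1(S';\Z)$. The class $f_*y-y$ dies in $H_1(S;\Z)$, so it has zero intersection with every class of $S'$. As the intersection form of $\widehat{S'}$ is non-degenerate, $f_*y-y$ dies in $H_1(\widehat{S'};\Z)$.

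Let $M'$ be a multicurve of $S'$ containing a curve which does not separate $S'$. Then $M\cup M'$ is a multicurve of $S$, and
\[(G_M)_{M'}=G_{M\cup M'},\qquad p(M\cup M')=p(M)+p(M'),\qquad h(M\cup M')<h(M),\]
where $p(M')$ is computed in $S'$. By induction, $(G_M)_{M'}$ is concentrated in degree $d-p(M)-p(M')$. Proposition \ref{prop_genus}, applied to $S'$, to $G_M$ and to the integer $d-p(M)$, gives \eqref{eq_claim}.

The case $M=\varnothing$ of \eqref{eq_claim} is the first assertion of the theorem. For the second, let $M$ be a cut system of $S$. By \eqref{eq_claim}, the inclusion $G\subseteq\widehat\I(S)$ satisfies the hypothesis of Proposition \ref{prop_genus}, so $\bt_d(G)\geq\bt_d(G_M)$. By Lemma \ref{lem_cutsystem}, $\rho$ identifies $G_M$ with a subgroup of infinite index of $P_M$. By thickness, this subgroup contains some $\Gamma_lP_M$. Since $P_M$ has length $d$, Theorem \ref{th_adp} gives $\bt_d(G_M)=\infty$.
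\end{proof}

\section{Second application: dimension of the Johnson filtration}\label{sec_second}

In this section, $S$ is closed, of genus $g\geq2$. We write $\I$ and $J_k$ for $\I(S)$ and $J_k(S)$, and we put $d=2g-3$. The upper bounds that we need are known.

\begin{theo}\textup{\cite[Th.\ B and Prop.\ 6.2]{BBM}.}\label{th_upper}
We have $\cd J_2=d$. For every cell $\sigma$ of $\mathcal B_x$, the stabilizer of $\sigma$ in $J_2$ has cohomological dimension at most $d-\dim\sigma$.
\end{theo}

\subsection{The answer to Farb's problem}

\begin{theo}\label{th_cd}
Every thick subgroup of $\I$ contained in $J_2$ has cohomological dimension $2g-3$. In particular, for all $k\geq2$,
\[\cd J_k=2g-3,\]
and $\cd\Gamma_k\I=2g-3$ if $g\geq3$.
\end{theo}

\begin{proof}
Let $G$ be such a subgroup. By Theorem \ref{th_upper}, $\cd G\leq d$. By Theorem \ref{th_l2}, $H_d(G;\D_G)\neq0$, so $\cd G\geq d$. The groups $J_k$ and $\Gamma_k\I$ are contained in $J_2$ when $k\geq2$, and Proposition \ref{prop_thick} applies to them.
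\end{proof}

\subsection{The top homology}

To pass from a vertex stabilizer to the whole group with integral coefficients, we follow \cite{BBM} and \cite[\S 3]{Gaifullin2}. Corollary \ref{cor_top} supplies the homology classes.

\begin{theo}\label{th_top}
For all $k\geq2$, the group $H_{2g-3}(J_k;\Z)$ contains a free $\Z[\I/J_k]$-module of infinite rank.
\end{theo}

\begin{proof}
Fix an oriented cut system $M$, and let $x$ be the sum of the classes of its curves. Put
\[N=J_k,\qquad\Lambda=\I/N,\qquad\Lambda_M=\I_M/N_M\subseteq\Lambda.\]

Consider the spectral sequence \eqref{eq_ss} for the action of $N$ on $\mathcal B_x$, with coefficients in $\Z$. By Theorem \ref{th_upper}, $E^1_{p,q}=0$ whenever $p+q>d$. So no differential reaches the position $(0,d)$, and $E^1_{0,d}$ injects into $H_d(N;\Z)$.

The $N$-orbits contained in the $\I$-orbit of the vertex $M$ are indexed by $\Lambda/\Lambda_M$. For $f\in\I$, the summand of $E^1_{0,d}$ attached to $fM$ is the translate by $f$ of the one attached to $M$. We thus get an injection of $\Lambda$-modules
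\[\Z\Lambda\otimes_{\Z\Lambda_M}H_d(N_M;\Z)\hookrightarrow H_d(N;\Z).\]
It remains to find a free $\Z\Lambda_M$-module of infinite rank in $H_d(N_M;\Z)$.

By Lemma \ref{lem_cutsystem}, $\rho$ identifies $N_M\subseteq\I_M$ with normal subgroups of $P_M$, and there is an extension
\[1\longrightarrow\Lambda_M\longrightarrow P_M/N_M\longrightarrow\Z^r\longrightarrow1\]
with $r\geq1$. The middle group is nilpotent because $N$ is thick, and it is torsion-free because $\Lambda$ is. By Corollary \ref{cor_top}, $H_d(N_M;\Z)$ contains a copy of $\Z[P_M/N_M]$. This copy is free of infinite rank over $\Z\Lambda_M$.
\end{proof}

\end{document}
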